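# Quantitative relaxation of exterior wave maps in all dimensions, and their late-time tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-energy equivariant wave map outside a ball in $\mathbb R^d$, $d\ge3$, scatters to a harmonic map. This holds in every equivariance class and for general rotationally symmetric targets. The proof uses neither concentration compactness nor channels of energy. It gives a global space-time bound, polynomial in the energy for sphere targets, and decay rates for large data. For spheres in odd dimensions we determine the exact late-time tail. For $d=3$ this proves the laws $t^{-5}$ and $t^{-2\ell-2}$ observed numerically by Bizoń, Chmaj and Maliborski.

## 1. Introduction

Let $d\ge3$ and $b\in\mathbb R$. Let $g\in C^\infty(\mathbb R)$ satisfy $g(0)=0\ne g'(0)$, and put $f=gg'$. We study

$$
\psi_{tt}-\psi_{rr}-\frac{d-1}{r}\psi_r+\frac{f(\psi)}{r^2}=0\quad(r>1),\qquad \psi(t,1)=b,\quad \psi(t,\infty)=0. \tag{1.1}
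$$

The conserved energy is
$$
\mathcal E(\psi)=\frac12\int_1^\infty\Big(\psi_t^2+\psi_r^2+\frac{g(\psi)^2}{r^2}\Big)r^{d-1}dr .
$$

This is the equation of equivariant wave maps from the exterior of the unit ball into a rotationally symmetric target. The *sphere case* is
$$
g=\sqrt\Lambda\,\sin\psi,\qquad \Lambda=\ell(\ell+d-2),\qquad \ell=1,2,\dots
$$
For $d=3$ and $b=-n\pi$, the function $\psi+n\pi$ is the degree $n$ wave map of [KLS, KLLS]. The choice $g=\sqrt{d/2}\,\psi(2+\psi)$ gives equivariant Yang–Mills fields outside a ball in $\mathbb R^{d+2}$.

### Previous results

The following results concern the sphere case with $d=3$.

- Bizoń, Chmaj and Maliborski [BCM] conjectured that every solution relaxes to the harmonic map of its degree. For localized perturbations they observed numerically the rate $t^{-5}$ if $\ell=1$ and $t^{-2\ell-2}$ if $\ell\ge2$, as predicted by the formal computation in [BCRZ].
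- Lawrie and Schlag [LS] proved scattering in degree zero and asymptotic stability in higher degrees, for $\ell=1$.
- Kenig, Lawrie and Schlag [KLS] proved scattering for all data when $\ell=1$.
- Kenig, Lawrie, Liu and Schlag [KLLS] extended this to all $\ell$. To my knowledge this is the best previous result for (1.1).

Analogous theorems are known for wave maps on a wormhole [R], the exterior superquintic equation [DY], and the Skyrme model [J]. These large-data proofs are qualitative and give no explicit bound or rate. They rely on exterior energy estimates in odd dimensions, which fail in that form in even dimensions [CKS].

### New results

Define $m$, $\gamma>d-2$ and $\nu>0$ by
$$
m=\tfrac{d-1}2,\qquad \gamma(\gamma-d+2)=g'(0)^2,\qquad \nu=\gamma-m .
$$
Then $\nu(\nu+1)=m(m-1)+g'(0)^2$. In the sphere case $\nu=\ell+\frac{d-3}2$.

In Section 2 we construct an energy-minimizing static solution $Q$ of (1.1). Put
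$$
\phi=r^m(\psi-Q),\qquad D^2=2\big(\mathcal E(\psi)-\mathcal E(Q)\big),\qquad e[\phi]=\phi_t^2+\phi_r^2+r^{-2}\phi^2 .
$$
We write $u=t-r$, $v=t+r$, $L=\partial_t+\partial_r$, $\underline L=\partial_t-\partial_r$ and $\Box=\partial_t^2-\partial_r^2$. Data are called *localized* if $\phi(0),\phi_t(0)\in C_c^\infty(1,\infty)$. They may be arbitrarily large.

Constants $C(E)$ depend only on $d$, $g$, $E$, and on $p$ in Theorem 2. **If $g',g'',g'''$ are bounded, as in the sphere case, then $C(E)\le C(1+E)^C$.**

**Theorem 1.** *Let $d\ge3$, and let $\psi$ be any solution of (1.1) with energy at most $E$. Then*
$$
\operatorname*{ess\,sup}_{r>1}\int_{\mathbb R}e[\phi](t,r)\,dt\le C(E)D^2. \tag{1.2}
$$
*Moreover, $\psi$ scatters to $Q$. That is, there are solutions $\xi_\pm$ of*
$$
\Box\xi+\nu(\nu+1)r^{-2}\xi=0,\qquad \xi(t,1)=0, \tag{1.3}
$$
*of energy $\mathcal E(\psi)-\mathcal E(Q)$, such that $\int_1^\infty e[\phi-\xi_\pm]\,dr\to0$ as $t\to\pm\infty$.*

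The function $r^{-m}\xi$ solves the linearization of (1.1) at $0$, so Theorem 1 contains the main theorems of [KLS, KLLS]. By (1.2), $Q$ is the only finite-energy static solution. The range $d\ge3$ is optimal: for $d=2$, the sphere case has no finite-energy static solution with $b=-n\pi\neq0$.

**Theorem 2.** *In the setting of Theorem 1, let $1<p<2$ and suppose that*
$$
I_p:=D^2+\int_1^\infty r^p\big((L\phi)^2+r^{-2}\phi^2\big)(0,r)\,dr<\infty .
$$
*Then, whenever $u=t-r\ge1$,*
$$
\int_1^r e[\phi](t,s)\,ds\le C(E)I_p\,u^{-p},\qquad |\phi(t,r)|^2\le C(E)I_p\min(r,u)\,u^{-p}. \tag{1.4}
$$

For the last theorem, define the linearized potential and the nonlinear remainder by
$$
U=r^{-2}\big(m(m-1)+f'(Q)\big),\qquad N=\Box\phi+U\phi .
$$

**Theorem 3.** *Consider the sphere case with $d\ge3$ odd, any $\ell$ and $b$, and localized data. Put $k=\max(d+1,\nu+2)$.*

*(a) There is a constant $C$, depending on the data, such that for $t\ge0$*
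$$
|\psi(t,r)-Q(r)|\le C\,r^\ell\,(t+r)^{-\nu-1}\langle t-r\rangle^{1-k}.
$$

*(b) As $r\to\infty$ with $u$ fixed, there are expansions $\phi\sim\sum_{j\ge0}\phi_j(u)r^{-j}$ and $N\sim\sum_{j\ge d+1}N_j(u)r^{-j}$, with $N_{d+1}=\frac23\Lambda\phi_0^3$. Let $Z$ solve $Z''=UZ$ with $Z(1)=0$ and $Z\sim r^{\nu+1}/(2\nu+1)$ at infinity. Then, locally uniformly in $r$,*
$$
\lim_{t\to\infty}t^{\nu+k}\phi(t,r)=\mathfrak c\,Z(r),\qquad 
\mathfrak c=\frac{(-1)^\nu\,2^{\nu+k-1}\,\nu!\,(k-2)!}{(2\nu)!\,(k-2-\nu)!}\int_{\mathbb R}N_k(u)\,du .
$$

*(c) For every such $d,\ell,b$ there are localized data with $\mathfrak c\ne0$.*

For $d=3$, the exponent $\nu+k$ is $5$ if $\ell=1$ and $2\ell+2$ if $\ell\ge2$. For the equation of [KLS] the coefficient is $\mathfrak c=-\frac{64}3\int\phi_0^3\,du$. We do not determine the sharp rate in even dimensions.

### Method and credit

The stable manifold of the static equation gives a Bogomol'nyi-type identity [B] in every dimension. It turns (1.1) into a first-order system whose coefficients tend to a constant as $r\to\infty$, uniformly in time. Such factorizations are familiar for $d=2$ (see [RS]). The main new step is Proposition 3.1, a local energy estimate for this system that requires no smallness and no control of time derivatives of the coefficients.

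Theorem 2 then follows by the $r^p$ method of Dafermos and Rodnianski [DR]. In Theorem 3, the use of $r^2L$ and of higher radiation fields to locate the tail follows ideas of [AAG, BCRZ, LO]. No result from these papers is assumed.

## 2. A first-order system

**Lemma 2.1.** *There is $P\in C^\infty(\mathbb R)$ with $P(0)=0$, $P'(0)=\gamma$, $yP(y)>0$ for $y\ne0$, and*
$$
PP'-(d-2)P=f,\qquad |P'-(d-2)|\le|g'|. \tag{2.1}
$$
*If $f$ is odd, so is $P$.*

*Proof.* The planar system $\dot y=-w$, $\dot w=-(d-2)w-f(y)$ has a saddle at the origin, with stable eigenvalue $-\gamma$. Its local stable manifold is a smooth graph $w=P(y)$ with $P'(0)=\gamma$. Invariance of this graph is the equation in (2.1).

Continue $P$ on each side of $0$ as a solution of $P'=d-2+gg'/P$. With $G(y)=\int_0^yP$, integration of (2.1) gives
$$
P^2=g^2+2(d-2)G. \tag{2.2}
$$
Since $G$ increases with $|y|$, the function $P$ cannot return to zero, and $|P|\ge|g|$. This gives the bound on $P'$, and hence global existence. Oddness follows from uniqueness of the stable manifold. ∎

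The function $\Xi(y)=y\exp\int_0^y(\gamma/P(s)-1/s)\,ds$ is smooth, with $\Xi'>0$ and $P\Xi'=\gamma\Xi$. Define
$$
Q(r)=\Xi^{-1}\big(\Xi(b)r^{-\gamma}\big). \tag{2.3}
$$
Then $rQ'=-P(Q)$ and $Q(1)=b$, and $Q$ has finite energy. Set
$$
V=r^m\psi_t,\qquad W=r^m\Big(\psi_r+\frac{P(\psi)}r\Big),
$$
$$
\kappa=P'(\psi)-m,\qquad \tilde\kappa=\int_0^1P'\big(Q+s(\psi-Q)\big)\,ds-m .
$$
By (2.1),
$$
\psi_{rr}+\frac{d-1}r\psi_r-\frac{f(\psi)}{r^2}=r^{-m}\Big(W_r-\frac\kappa rW\Big).
$$
Thus $Q$ is static, and every solution of (1.1) satisfies
$$
V_t=W_r-\frac\kappa rW,\quad W_t=V_r+\frac\kappa rV,\quad \phi_t=V,\quad \phi_r=W-\frac{\tilde\kappa}r\phi,\quad \phi(t,1)=0. \tag{2.4}
$$

By (2.2), $W^2=r^{d-1}(\psi_r^2+g(\psi)^2/r^2)+2\partial_r(r^{d-2}G(\psi))$. Finite energy gives $r^{d-2}\psi^2\to0$ as $r\to\infty$. Hence $\mathcal E(Q)=G(b)$ and
$$
D^2=\int_1^\infty(V^2+W^2)\,dr. \tag{2.5}
$$
In particular $Q$ minimizes the energy.

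Cauchy–Schwarz gives $|\psi|,|Q|\le(2E/r)^{1/2}$. Therefore
$$
|\kappa-\nu|,\ |\tilde\kappa-\nu|\ \le\ \mu(r):=\sup_{y^2\le2E/r}|P'(y)-\gamma|\ \le\ C(E)r^{-1/2}. \tag{2.6}
$$
If $g'$ is bounded, (2.1) gives the better bound
$$
\mu(r)\le C\min\big(1,(E/r)^{1/2}\big). \tag{2.7}
$$
The second-order equation for $\phi$ is
$$
\Box\phi+\frac{\nu(\nu+1)}{r^2}\phi=h,\qquad |h|\le C(E)r^{-5/2}|\phi|, \tag{2.8}
$$
where $h=-r^{m-2}\big(f(\psi)-f(Q)-f'(0)(\psi-Q)\big)$.

By Hardy's inequality, $\phi\mapsto h$ is Lipschitz on bounded sets from $\dot H^1_0(1,\infty)$ to $L^2$. The standard energy method therefore gives global well-posedness in the energy space, with continuous dependence and finite propagation speed. Localized data are dense, and their solutions are smooth.

## 3. The local energy estimate

In this section, constants $C$ and $c$ depend only on $\nu$.

**Proposition 3.1.** *Let $\nu>0$. Let $(\phi,V,W)$ be a smooth solution of (2.4) on $\mathbb R\times[1,\infty)$ that vanishes for large $r-|t|$. Assume only that $|\kappa-\nu|,|\tilde\kappa-\nu|\le\mu(r)$, where*
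$$
\eta(r):=\int_r^\infty\mu(s)\frac{ds}s<\infty\qquad(r\ge1).
$$
*Put $K=e^{\eta(1)}$, and choose $R\ge1$ with $\eta(R)\le cK^{-8\nu}$. Then $D^2=\int(V^2+W^2)\,dr$ is conserved, and*
$$
\sup_{r\ge1}\int_{\mathbb R}\big(V^2+W^2+r^{-2}\phi^2\big)\,dt\le CK^{8+8\nu}R^{2\nu}D^2 .
$$

*Proof.* Conservation follows from $\partial_t(V^2+W^2)=2\partial_r(VW)$ and $V(t,1)=0$. Solving the equation for $\phi_r$ gives
$$
|\phi(t,r)|\le K\int_1^r(s/r)^\nu|W(t,s)|\,ds\le Kr^{1/2}D. \tag{3.1}
$$

We treat $r$ as the evolution variable. Below, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(dt)$. Take $\chi\in C_c^\infty(\mathbb R_t)$ with $0\le\chi\le1$ and $\int|\chi'|\le2$. Put
$$
X=\chi V,\qquad Y=\chi W,\qquad B(r)^2=\|X(r)\|^2+\|Y(r)\|^2,\qquad S=\sup_{r\ge R}B(r)<\infty .
$$
Then
$$
X_r=Y_t-\frac\nu rX+F_1,\qquad Y_r=X_t+\frac\nu rY+F_2, \tag{3.2}
$$
where
$$
F_1=-\chi'W-\frac{\kappa-\nu}rX,\qquad F_2=-\chi'V+\frac{\kappa-\nu}rY.
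$$

*Step 1: $B$ controls $\phi$ at the same radius.* We have
$$
(B^2)'=\frac2r\int\kappa\,(Y^2-X^2)\,dt-4\int\chi\chi'VW\,dt .
$$
The last term has $L^1(dr)$ norm at most $4D^2$, and $|\kappa|\le\nu+\mu$. Gronwall's inequality gives
$$
B(s)\le K(r/s)^\nu\big(B(r)+2D\big)\qquad(1\le s\le r). \tag{3.3}
$$
Insert this in (3.1) and use Minkowski's inequality. The powers of $s/r$ cancel, leaving
$$
\|\chi\phi(r)\|\le K^2r\big(B(r)+2D\big). \tag{3.4}
$$

Now fix $r\ge R$, $0<\delta\le1$ and $M\ge1$, and put $\lambda=\delta/r$. Fix an even $\sigma\in C_c^\infty(-2,2)$ with $0\le\sigma\le1$ and $\sigma=1$ on $[-1,1]$. Let $\Pi$ be the Fourier multiplier $\sigma(\omega/\lambda)$ in time, and let $\Pi^\perp=1-\Pi$.

*Step 2: low frequencies.* We use $\|\Pi\partial_t\|_{L^2\to L^2}\le2\lambda$ and $\|\Pi\|_{L^1\to L^2}\le C\lambda^{1/2}$. Since $X=\partial_t(\chi\phi)-\chi'\phi$, the bounds (3.1) and (3.4) give
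$$
\|\Pi X(r)\|\le2\delta K^2(S+2D)+CKD. \tag{3.5}
$$
Next, (3.2) gives
$$
Y(r)=M^{-\nu}Y(Mr)-\int_r^{Mr}(r/s)^\nu(X_t+F_2)(s)\,ds .
$$
For each $t$ we have $\int_r^{Mr}|V|\,ds\le(Mr)^{1/2}D$. Hence
$$
\|\Pi Y(r)\|\le\big(M^{-\nu}+2\delta M+\eta(R)\big)S+CM^{1/2}D. \tag{3.6}
$$

*Step 3: high frequencies.* Keep $\lambda$ fixed, and let the radius $s$ range over $[r,\infty)$. The operators $\Pi^\perp$ and $\mathcal I=\lambda\partial_t^{-1}\Pi^\perp$ are convolutions with measures of total variation at most $C$. For $\mathcal I$ this follows by scaling, since $(1-\sigma(\omega))/\omega\in H^1(\mathbb R)$. Put
$$
H=\|\Pi^\perp X\|^2+\|\Pi^\perp Y\|^2,\qquad H_-=\|\Pi^\perp Y\|^2-\|\Pi^\perp X\|^2,
$$
$$
J=\lambda^{-1}\langle\mathcal IX,\Pi^\perp Y\rangle .
$$
Plancherel gives $|J|\le H/(2\lambda)$. From (3.2),
$$
H'=\frac{2\nu}sH_-+\mathcal R_1,\qquad J'=H_-+\lambda^{-1}\mathcal R_2,
$$
where
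$$
\mathcal R_1=2\langle\Pi^\perp X,\Pi^\perp F_1\rangle+2\langle\Pi^\perp Y,\Pi^\perp F_2\rangle,
$$
$$
\mathcal R_2=\langle\mathcal IF_1,\Pi^\perp Y\rangle+\langle\mathcal IX,\Pi^\perp F_2\rangle .
$$
Estimate the terms containing $\chi'$ by pairing $L^1_tL^2_s$ with $L^\infty_tL^2_s$. The other terms are at most $C\mu(s)s^{-1}B(s)^2$. Thus
$$
\int_r^\infty(|\mathcal R_1|+|\mathcal R_2|)\,ds\le C\big(D^2+\eta(R)S^2\big).
$$

Let $a(s)=2\nu/(s+2\nu/\lambda)\le\lambda$ and $\tilde H=H-aJ$. Then $H/2\le\tilde H\le3H/2$, and
$$
\tilde H'\ge-2w\tilde H-|\mathcal R_1|-|\mathcal R_2|,\qquad w=\frac{2\nu}s-a+\frac{|a'|}{2\lambda}\ge0 .
$$
Here $\int_r^\infty w\,ds\le2\nu\log(1+2\nu/\delta)+\frac12$. Since $\tilde H$ vanishes for large $s$, Gronwall's inequality gives
$$
H(r)^{1/2}\le C\delta^{-2\nu}\big(D+\eta(R)^{1/2}S\big). \tag{3.7}
$$

*Step 4: absorption.* Choose $M=8^{1/\nu}$ and $\delta=(16MK^2)^{-1}$. If $c$ is small enough, then
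$$
\eta(R)+C\delta^{-2\nu}\eta(R)^{1/2}\le\tfrac18.
$$
Adding (3.5)–(3.7), we get $B(r)\le\frac12S+CK^{1+4\nu}D$ for every $r\ge R$. Hence $S\le CK^{1+4\nu}D$.

Now (3.3) bounds $B$ on $[1,R]$, and (3.4) bounds $\chi\phi/r$. Letting $\chi\uparrow1$ finishes the proof. ∎

## 4. Proof of Theorem 1

For localized data, (1.2) follows from (2.4)–(2.6) and Proposition 3.1. Under (2.7) we have $K\le C(1+E)^C$ and $\eta(R)\le C(E/R)^{1/2}$, so the constant is polynomial in $E$.

For general data, approximate by localized data. For every bounded interval $I\subset(1,\infty)$ and every $T$, the inequality
$$
\int_I\int_{-T}^Te[\phi]\,dt\,dr\le C(E)|I|D^2
$$
passes to the limit. Lebesgue differentiation then gives (1.2).

Let $S_0(t)$ be the group of (1.3), acting on $\vec\xi=(\xi,\xi_t)$. It is unitary for the norm
$$
\|\vec\xi\|_*^2=\int\big(\xi_t^2+(\xi_r+\nu\xi/r)^2\big)dr=\int\big(\xi_t^2+\xi_r^2+\nu(\nu+1)r^{-2}\xi^2\big)dr .
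$$
Let $\xi$ solve (1.3) with $C_c^\infty$ data. Proposition 3.1 with $\kappa=\tilde\kappa=\nu$ gives $\|\xi_t\|_{L^\infty_rL^2_t}\le C\|\vec\xi\|_*$. By (2.8), $\frac d{dt}\langle\vec\phi,\vec\xi\rangle_*=\int h\,\xi_t\,dr$. Duality therefore gives
$$
\|S_0(-t_2)\vec\phi(t_2)-S_0(-t_1)\vec\phi(t_1)\|_*\le C\int_1^\infty\|h(\cdot,r)\|_{L^2(t_1,t_2)}\,dr .
$$
By (1.2) and (2.8), $\|h(\cdot,r)\|_{L^2(\mathbb R)}\le C(E)Dr^{-3/2}$. By dominated convergence, $S_0(-t)\vec\phi(t)$ has limits as $t\to\pm\infty$. These limits are the data of $\xi_\pm$.

Finally, $W-(\phi_r+\nu\phi/r)=(\tilde\kappa-\nu)\phi/r$ is $O(r^{-1})$ uniformly in $t$. It tends to zero as $|t|\to\infty$ for almost every $r$, because $\phi(\cdot,r)\in H^1(\mathbb R)$ by (1.2). So it tends to zero in $L^2(dr)$, and (2.5) gives $\|\vec\xi_\pm\|_*=D$. ∎

## 5. Proof of Theorem 2

By truncation and mollification, it suffices to treat localized data. Implicit constants in this section have the form $C(E)$. For $\tau\ge0$ put
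$$
\mathcal F_q(\tau)=\int_1^\infty r^q(L\phi)^2(\tau+r,r)\,dr,\qquad 
\mathcal D(t,\tau)=\int_1^{t-\tau}(V^2+W^2)(t,r)\,dr .
$$
We have $V+W=L\phi+\tilde\kappa\phi/r$. Local conservation, and Hardy's inequality along the ray $u=\tau$, give
$$
\mathcal D(t,\tau)=\int_1^{t-\tau}(V+W)^2(\tau+r,r)\,dr\lesssim\mathcal F_0(\tau). \tag{5.1}
$$

Next we localize (1.2). At a time $T>\tau+1$, keep $(\psi,\psi_t)$ on $r\le T-\tau$. Extend it to larger $r$ by solving $r\psi_r=-P(\psi)$ and setting $\psi_t=0$. By (2.5), the new data have $D^2=\mathcal D(T,\tau)$, and hence energy at most $E$. Their solution agrees with $\psi$ on $\{t\le T,\ u\ge\tau\}$. Apply Theorem 1 to it and let $T\to\infty$:
$$
\operatorname*{ess\,sup}_r\int_{\tau+r}^\infty e[\phi]\,dt\lesssim\mathcal F_0(\tau). \tag{5.2}
$$

Write $c_\nu=\nu(\nu+1)$. For $0<q<2$, equation (2.8) gives
$$
\underline L\big(r^q(L\phi)^2\big)+L\big(c_\nu r^{q-2}\phi^2\big)+qr^{q-1}(L\phi)^2+(2-q)c_\nu r^{q-3}\phi^2=2r^qh\,L\phi. \tag{5.3}
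$$
There is $R_1\le C(E)$ such that, for $r\ge R_1$, the right side is at most half the sum of the last two terms on the left.

Integrate (5.3) over $\{\tau\le u\le\tau',\ t\le T\}$, and use (5.2) on $r\le R_1$. The boundary terms at $r=1$ and $t=T$ are nonnegative. Letting $T\to\infty$ gives
$$
\sup_{\tau'\ge\tau}\mathcal F_q(\tau')+\int_\tau^\infty\mathcal F_{q-1}(\tau')\,d\tau'\lesssim\mathcal F_q(\tau). \tag{5.4}
$$
Integrating instead over $\{0\le t\le T,\ u\le0\}$, and using (1.2), gives $\mathcal F_p(0)\lesssim I_p$.

Put $A=\mathcal F_p(0)$. By (5.4) with $q=p$ and $q=p-1$, we have $\mathcal F_p(\tau)\lesssim A$ and $\mathcal F_{p-1}(\tau)\lesssim A/\tau$. Hölder's inequality gives
$$
\mathcal F_1\le\mathcal F_{p-1}^{\,p-1}\mathcal F_p^{\,2-p}\lesssim A\tau^{1-p}.
$$
Since $\mathcal D(t,\tau)$ decreases in $\tau$, (5.1) and (5.4) with $q=1$ give
$$
\mathcal D(t,\tau)\lesssim\tau^{-1}\int_{\tau/2}^\tau\mathcal F_0\lesssim A\tau^{-p}.
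$$
By the first inequality in (3.1) and Hardy's inequality, this proves the energy bound in (1.4) and the bound $|\phi|^2\lesssim Aru^{-p}$.

Finally, integrate $L\phi$ along the outgoing ray from $r=1$. For any $\rho>0$,
$$
|\phi|\lesssim\rho^{(2-p)/2}\mathcal F_{p-1}(u)^{1/2}+\rho^{(1-p)/2}\mathcal F_p(u)^{1/2}.
$$
Taking $\rho=u$ gives $|\phi|^2\lesssim Au^{1-p}$. ∎

For localized data we have proved (1.4) with $\mathcal F_p(0)$ in place of $I_p$. We use this in §6.7.

## 6. Proof of Theorem 3

Now $m,\nu,\gamma$ are positive integers. Put
$$
\alpha_*=\nu+k,\qquad x=1/r,\qquad \varrho=\min(r,\langle u\rangle),\qquad \beta(v)=\phi_r(v-1,1).
$$
We first show that decay of $\beta$ gives decay of $\phi$ everywhere. We then show that decay of $\phi$ improves the decay of $\beta$ by a fixed power, until the exponent $\alpha_*$ is reached.

### 6.1. Setup

By (2.3), $Q$ is a smooth function of $x\in[0,1]$, and $Q=O(x^\gamma)$. We have $\Box\phi=-x^2\mathcal G(x,\phi)$, where
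$$
\mathcal G=m(m-1)\phi+x^{-m}\big(f(Q+x^m\phi)-f(Q)\big)
$$
is smooth on $[0,1]\times\mathbb R$. Since $|f'|\le\Lambda$,
$$
|\Box\phi|\le\nu(\nu+1)r^{-2}|\phi|. \tag{6.1}
$$
Taylor's formula gives, with smooth functions $n_1,n_2$,
$$
N=x^{d+1}\mathcal N,\qquad \mathcal N=\tfrac23\Lambda\phi^3+x^\nu\phi^2n_1(x,\phi)+x^m\phi^4n_2(x,\phi). \tag{6.2}
$$

Let the data of $\phi$ be supported in $r<R_0$, and let $\Omega=\{v\ge R_0,\ r\ge1\}$. In $\Omega$, the function $\phi$ vanishes for $u\le-R_0$. The rest of $\Omega$ lies in $t\ge0$.

For $t\ge0$ and any smooth $w$ with $w(t,1)=0$, d'Alembert's formula reads
$$
w=w_{\rm free}+\tfrac12\iint_\Delta\Box w,\qquad \Delta=\{t'\ge0,\ u'\le u,\ u+2\le v'\le v\}. \tag{6.3}
$$
Here $w_{\rm free}$ solves $\Box w_{\rm free}=0$ with the same data and boundary condition. The weight $r^{-2}$ is integrable along outgoing rays. So (6.1), (6.3) and Gronwall's inequality in $u$ show that $\phi$ is bounded on each set $\{t\ge0,\ u\le u_1\}$. Together with Theorem 2 for $p=5/3$, this gives a number $\varepsilon$, not necessarily small, such that
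$$
|\phi|\le\varepsilon\langle u\rangle^{-1/3}\quad\text{in }\Omega. \tag{6.4}
$$

In §§6.2–6.6, implicit constants depend on the solution only through $R_0$ and an upper bound for $\varepsilon$.

### 6.2. Regularity along outgoing rays

In the coordinates $(u,x)$ we have $L=-x^2\partial_x$ and $\underline L=2\partial_u+x^2\partial_x$. The equation becomes
$$
2\partial_u\partial_x\phi+\partial_x(x^2\partial_x\phi)=\mathcal G(x,\phi). \tag{6.5}
$$
We claim that, for every $j\ge0$,
$$
|\partial_x^j\phi|\lesssim\varepsilon\varrho^j\quad\text{in }\Omega. \tag{6.6}
$$
The case $j=0$ follows from (6.4). For $j\ge1$, differentiating (6.5) $j-1$ times gives
$$
\underline L\big(x^{2j}\partial_x^j\phi\big)=x^{2j}\Big(\partial_x^{j-1}\big(\mathcal G(x,\phi)\big)-j(j-1)\partial_x^{j-1}\phi\Big).
$$
By induction and $\mathcal G(x,0)=0$, the bracket is $O(\varepsilon\varrho^{j-1})$. Integrate along the incoming ray from $u=-R_0$:
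$$
|\partial_x^j\phi|\lesssim\varepsilon r^{2j}\int_r^{r+(u+R_0)/2}s^{-2j}\min(s,\langle u\rangle)^{j-1}ds\lesssim\varepsilon\varrho^j .
$$
This proves (6.6). The same bound follows for $\mathcal N$.

In particular, $\phi$ and $\mathcal N$ are smooth in $x$ up to $x=0$, which gives the expansions in (b). Also $|\beta(v)|\lesssim\varepsilon$ for $v\ge R_0$.

At $x=1$ we have $\phi=0$. There, the differentiated form of (6.5) expresses each $\partial_u\partial_x^j\phi$ as a polynomial, without constant term, in the $\partial_x^l\phi$. By induction, all $\partial_u^l\partial_x^j\phi$ and $\partial_u^l\partial_x^j\mathcal N$ are $O(\varepsilon)$ at $x=1$.

### 6.3. From the boundary to the interior

Fix $0\le\alpha\le\alpha_*$. In §§6.3–6.5 we assume
$$
|\beta(v)|\lesssim\varepsilon v^{-\alpha}\qquad(v\ge R_0). \tag{H$_\alpha$}
$$
We have just proved (H$_0$). We claim that (H$_\alpha$) implies
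$$
|\phi|\lesssim\varepsilon\varrho^{\nu+1}\langle u\rangle^{-\alpha}\quad\text{in }\Omega. \tag{6.7}
$$

Only the region $u\ge R_0$ needs proof. There the function
$$
\Phi=r^{\nu+1}\int_{-1}^1(1-s^2)^\nu(t+rs)^{-\alpha}ds
$$
is positive and solves $-\Box\Phi=\nu(\nu+1)r^{-2}\Phi$. Convexity of $t^{-\alpha}$ gives $\Phi_r(t,1)\gtrsim t^{-\alpha}$.

With $r$ as the evolution variable, d'Alembert's formula is
$$
2w(t,r)=w(u+1,1)+w(v-1,1)+\int_{u+1}^{v-1}w_r(s,1)\,ds-\iint_{1\le r'\le r-|t-t'|}\Box w. \tag{6.8}
$$
Apply it to $\phi$ and to $\Phi$, and use (6.1). For large $C$, the function $w=(|\phi|-C\varepsilon\Phi)_+$ satisfies $w\lesssim\iint r'^{-2}w$ over these triangles. So $w=0$ by Gronwall's inequality.

Clearly $\Phi\lesssim r^{\nu+1}u^{-\alpha}$. If $\alpha>\nu+1$, then also
$$
\Phi\lesssim\int_0^\infty y^\nu(u+y)^{-\alpha}dy\lesssim u^{\nu+1-\alpha}.
$$
If $\alpha\le\nu+1$, the bound $|\phi|\lesssim\varepsilon u^{\nu+1-\alpha}$ follows from (6.4). This proves (6.7).

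By (6.2), (6.4) and (6.7), $|\mathcal N|\lesssim\varepsilon\varrho^{\nu+1}\langle u\rangle^{-\alpha-1/3}$. For fixed $u\ge R_0$, each $x$ lies in an interval of length comparable to $1/\varrho$ on which $\varrho$ varies by at most a factor $2$. Rescale this interval to unit length and use
$$
\|F^{(j)}\|_\infty\lesssim\|F\|_\infty+\|F\|_\infty^{1-j/I}\|F^{(I)}\|_\infty^{j/I},
$$
with $I$ large and the top derivative bounded by (6.6). For every $j$ and every $\delta>0$ we obtain, in $\Omega$,
$$
|\partial_x^j\phi|\lesssim\varepsilon\varrho^{\nu+1+j}\langle u\rangle^{-\alpha+\delta},\qquad 
|\partial_x^j\mathcal N|\lesssim\varepsilon\varrho^{\nu+1+j}\langle u\rangle^{-\alpha-1/3+\delta}. \tag{6.9}
$$
Since $x\varrho\le1$, it follows that
$$
|L^jN|\lesssim\varepsilon r^{-d-1-j}\varrho^{\nu+1}\langle u\rangle^{-\alpha-1/4}. \tag{6.10}
$$
At $r=1$, a second interpolation, in $u$, gives $|\partial_t^lL^jN|\lesssim\varepsilon v^{-\alpha-1/4}$ for all $l,j$.

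For $v\ge R_0$ write
$$
[F](v)=\int_1^\infty F(v-r,r)\,dr .
$$
If $F$ vanishes for $u\le-R_0$, then $2\partial_v[F]=[LF]+F(v-1,1)$. Hence, for any smooth $w(r)$,
$$
\partial_v^j[wN]=2^{-j}[L^j(wN)]+O(\varepsilon v^{-\alpha-1/4}). \tag{6.11}
$$
Splitting at $r=v/4$ gives the following elementary bound along incoming rays:
$$
\int_1^{(v+R_0)/2}r^{-a}\varrho^{a-2}\langle u\rangle^{-a'}dr\lesssim v^{-\min(a,a')}\qquad(a\ge2,\ a'\ge0). \tag{6.12}
$$

### 6.4. An identity for $\beta$

Put
$$
\zeta(r)=\exp\int_r^\infty\big(P'(Q(s))-\gamma\big)\frac{ds}s,\qquad z=r^{-\nu}\zeta .
$$
Differentiating (2.1) shows that $z''=Uz$. Since $P$ is odd, $\zeta$ is smooth in $x$, with $\zeta=1+O(x^{2\gamma})$ and $\zeta'(r)=O(r^{-2\gamma-1})$. In particular $Z=z\int_1^rz^{-2}$ and $Z'(1)=1/z(1)$.

In the coordinates $(v,r)$ we have $\Box=-\partial_r^2-2\partial_v\partial_r$. For smooth $y(r)$, integration by parts gives
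$$
[yN]=y(1)\beta+[(Uy-y'')\phi]+2\partial_v[y'\phi]. \tag{6.13}
$$
Define
$$
b_j=2^j\binom\nu j\frac{(2\nu-j)!}{(2\nu)!}\quad(0\le j\le\nu),\qquad b_{\nu+1}=0,\qquad \Theta(s)=\sum_{j=0}^\nu b_js^j .
$$
Then $b_0=b_1=1$ and $j(2\nu+1-j)b_j=2(\nu+1-j)b_{j-1}$.

Take $y=b_jr^jz$ in (6.13), apply $\partial_v^j$, and sum over $j$. Substitute $z'=-\nu z/r+r^{-\nu}\zeta'$. The recursion cancels all integrals of $\phi$ that do not contain $\zeta'$, and we get
$$
z(1)\Theta(\partial_v)\beta=\mathcal M-\sum_{j=2}^{\nu+1}\partial_v^jX_j, \tag{6.14}
$$
where
$$
\mathcal M=\sum_{j=0}^\nu b_j\partial_v^j[r^{j-\nu}\zeta N],\qquad X_j=2(b_{j-1}-jb_j)\,[r^{j-1-\nu}\zeta'\phi].
$$
By (6.7), and (6.12) with $a=2\gamma+1=2\nu+d\ge\alpha_*$,
$$
|X_j|\lesssim\varepsilon v^{-\alpha}. \tag{6.15}
$$

To estimate $\mathcal M$, we use the operator identity
$$
\sum_{j=0}^\nu b_j2^{-j}L^j\,r^{j-\nu}=\frac{(-1)^\nu\nu!}{(2\nu)!}\,x^{2\nu+2}\,\partial_x^\nu\,x^{-2}.
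$$
Both sides are ordinary differential operators along outgoing rays. Both send $r^{-q}$, for every $q$, to
$$
\frac{(-1)^\nu\nu!}{(2\nu)!}(q-2)(q-3)\cdots(q-\nu-1)\,r^{-q-\nu}.
$$
For the left side this is the Chu–Vandermonde evaluation of ${}_2F_1(-\nu,1-\nu-q;-2\nu;1)$. So the identity holds, and (6.11) gives
$$
\mathcal M=\frac{(-1)^\nu\nu!}{(2\nu)!}[\mathcal A]+O(\varepsilon v^{-\alpha-1/4}),\qquad 
\mathcal A=x^{2\nu+2}\partial_x^\nu\big(x^{d-1}\zeta\mathcal N\big).
$$

At most $\min(\nu,d-1)$ derivatives can fall on $x^{d-1}$, and $\alpha_*=2\nu+d+1-\min(\nu,d-1)$. Hence (6.9) and $x\varrho\le1$ give
$$
|\mathcal A|\lesssim\varepsilon r^{-\alpha_*}\varrho^{\alpha_*-d}\langle u\rangle^{-\alpha-1/4}.
$$
By (6.12),
$$
|\mathcal M|\lesssim\varepsilon v^{-\min(\alpha_*,\,\alpha+1/4)}. \tag{6.16}
$$

Suppose now that $\alpha=\alpha_*$. The region $r\le v/4$ contributes $o(v^{-\alpha_*})$ to $[\mathcal A]$. In the remaining region, $v^{\alpha_*}|\mathcal A|\lesssim\langle u\rangle^{-d}$ and $|dr|=|du|/2$. For fixed $u$, as $v\to\infty$,
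$$
v/r\to2,\qquad r^{\alpha_*}\mathcal A\to\frac{(k-2)!}{(k-2-\nu)!}N_k(u).
$$
Dominated convergence gives
$$
v^{\alpha_*}\mathcal M(v)\to\mathfrak c\qquad\text{if }\alpha=\alpha_*. \tag{6.17}
$$

### 6.5. High frequencies of $\beta$

Let $\chi(v)$ be smooth, equal to $0$ for $v\le R_0$ and to $1$ for $v\ge R_0+1$. For $0<\lambda\le1$, let $\Pi$ and $\Pi^\perp$ be as in Section 3, now acting in $v$. Write $C_\lambda$ for constants of the form $C\lambda^{-C_0}$, where $C_0$ is independent of $\alpha$ and of the solution. We claim that
$$
|\Pi^\perp(\chi\beta)(v)|\le C_\lambda\,\varepsilon\langle v\rangle^{-\alpha-1/4}. \tag{6.18}
$$

*Jost solutions.* For $|\omega|\ge\lambda$, let $y(r,\omega)$ be the solution of
$$
-y''+2i\omega y'+Uy=0,\qquad (y,y')\to(1,0)\ \text{ as }r\to\infty.
$$
Define $a_0=1$ and $2a_{l+1}'=a_l''-Ua_l$, with $a_{l+1}(\infty)=0$. Then $a_l^{(j)}=O(r^{-l-j})$.

For any $I\ge2$, write $y=\sum_{l\le I}a_l(i\omega)^{-l}+\tilde y$. The remainder solves
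$$
\tilde y(r)=\int_r^\infty\frac{1-e^{-2i\omega(s-r)}}{2i\omega}\Big(U\tilde y+(Ua_I-a_I'')(i\omega)^{-I}\Big)(s)\,ds .
$$
The kernel is bounded by $\min(s,1/\lambda)$, and its $j$-th derivative in $\omega$ by $C_\lambda s^j$. Also $\exp\int_1^\infty\min(s,1/\lambda)|U|\,ds\le C_\lambda$. Gronwall's inequality and induction on $j$ give
$$
|\partial_\omega^j\tilde y|+|\partial_\omega^j\tilde y'|\le C_\lambda\,r^{j-I-1}\langle\omega\rangle^{-I}\qquad(j\le I). \tag{6.19}
$$
The Wronskian of $e^{-i\omega r}y$ and its conjugate is constant. This gives $|\omega|\le|y|(|\omega||y|+|y'|)$, and so $|y(1,\omega)|^{-1}\le C_\lambda$.

*Duality.* For $T\ge1$, let $Y(\cdot,r)$ have Fourier transform $\mathfrak m(\omega)y(r,\omega)$, where
$$
\mathfrak m(\omega)=\frac{\sigma(\omega/T)\big(1-\sigma(\omega/\lambda)\big)}{y(1,\omega)}.
$$
Then $-Y_{rr}+2Y_{vr}+UY=0$. By (6.19), $Y$ and $Y_r$ are Schwartz in $v$, uniformly in $r$.

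Test $\Box\phi+U\phi=N$, in the coordinates $(v,r)$, against $\chi(v)Y(v_0-v,r)$. No term arises at infinity, because $\phi$ is bounded and supported in $r\le(v+R_0)/2$. With $*$ denoting convolution in $v$, we get
$$
Y(\cdot,1)*(\chi\beta)=\int_1^\infty\Big(Y*(\chi N)+2Y_r*(\chi'\phi)\Big)dr. \tag{6.20}
$$

Take $J=\alpha_*+2$ and $I=2J$. The following bounds are uniform in $T$.

- The term $a_l(i\omega)^{-l}$ of $y$ contributes to the first integral the convolution of $\partial_v^J(\chi[a_lN])$ with the kernel of $\mathfrak m(\omega)(i\omega)^{-l-J}$. This kernel is bounded by $C_\lambda\langle v\rangle^{-J}$. By (6.10)–(6.12), $|\partial_v^J(\chi[a_lN])|\lesssim\varepsilon\langle v\rangle^{-\alpha-1/4}$.
- The kernel of $\mathfrak m\tilde y$ is bounded by $C_\lambda r^{-J}\langle v\rangle^{-J}$. By (6.10) and (6.12), $[r^{-J}|N|]\lesssim\varepsilon v^{-\alpha-1/4}$.
- We have $|\partial_\omega^jy'|\le C_\lambda\langle\omega\rangle^{-1}$ for $j\le J$, so $\|\langle v\rangle^JY_r\|_{L^2_v}\le C_\lambda$. The function $\chi'\phi$ is $O(\varepsilon)$ and has fixed compact support in $(v,r)$. So the second integral is at most $C_\lambda\varepsilon\langle v\rangle^{-J}$.

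Thus the right side of (6.20) is at most $C_\lambda\varepsilon\langle v\rangle^{-\alpha-1/4}$. As $T\to\infty$, the left side tends pointwise to $\Pi^\perp(\chi\beta)$. This proves (6.18).

### 6.6. Proof of (a) and (b)

For small $\lambda$, let $\Gamma_\lambda$ be the kernel of the multiplier $\sigma(\omega/\lambda)/\Theta(i\omega)$. Since $\Theta(0)=1$,
$$
\int\Gamma_\lambda=1,\qquad |\Gamma_\lambda^{(j)}(s)|\le C_{j,M}\lambda^{j+1}\langle\lambda s\rangle^{-M}\quad\text{for all }j,M .
$$
Fix $0<\theta\le1/8$ with $(C_0+2)\theta\le1/4$, where $C_0$ is the exponent in (6.18). Given a large $v$, take $\lambda=v^{-\theta}$.

Assume (H$_\alpha$). Multiply (6.14) by $\chi$, commute $\chi$ with the derivatives, and convolve with $\Gamma_\lambda$. The commutators are derivatives of $O(\varepsilon)$ functions supported in $[R_0,R_0+1]$. At the point $v$ they contribute $O(\varepsilon v^{-M})$ for every $M$. Each $X_j$ carries at least two derivatives, so (6.15) gives
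$$
z(1)\,\Pi(\chi\beta)(v)=\big(\Gamma_\lambda*\chi\mathcal M\big)(v)+O(\varepsilon\lambda^2v^{-\alpha}).
$$
Adding the high-frequency part (6.18), we obtain
$$
z(1)\beta(v)=\big(\Gamma_\lambda*\chi\mathcal M\big)(v)+O(\varepsilon v^{-\alpha-2\theta}). \tag{6.21}
$$

By (6.16) and (6.21), (H$_\alpha$) implies the same bound with exponent $\min(\alpha_*,\alpha+2\theta)$. Starting from (H$_0$), we reach the exponent $\alpha_*$ in finitely many steps.

Part (a) now follows from (6.7). Indeed, $\nu+1-m=\ell$, and $\varrho$ is comparable to $r\langle u\rangle/v$ on the support of $\phi$ in $t\ge0$. The part of $\{t\ge0\}$ outside $\Omega$ is bounded.

For $\alpha=\alpha_*$, (6.17) and (6.21) give $v^{\alpha_*}\beta(v)\to\mathfrak c/z(1)=\mathfrak cZ'(1)$. Put
$$
w_T(s,r)=T^{\alpha_*}\phi(T+s,r)-\mathfrak cZ(r).
$$
Then $w_T(s,1)=0$. As $T\to\infty$, both $\partial_rw_T(s,1)$ and $(\Box+U)w_T=T^{\alpha_*}N(T+s,r)$ tend to zero locally uniformly. By (6.8) and Gronwall's inequality, $w_T\to0$ locally uniformly. This proves (b).

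### 6.7. Proof of (c)

We add a rapidly oscillating outgoing wave to a fixed linear wave, and show that this changes $\int N_k$.

For $q\in C_c^\infty(-\infty,-1)$, put $B_\omega=q(u)\cos(\omega u)$. On $t\ge0$ this function satisfies $LB_\omega=0$ and vanishes at $r=1$. The integral of $U$ over the slice $\{u'=\text{const}\}$ of the region $\Delta$ in (6.3) is bounded and Lipschitz in $u'$, uniformly in $\Delta$. Integrating by parts in $u'$ gives
$$
\iint_\Delta UB_\omega=O(1/\omega). \tag{6.22}
$$

Let $A$ solve $(\Box+U)A=0$ and $A(t,1)=0$, with $C_c^\infty$ data. By (6.3) and Gronwall's inequality, $A_0(u)=\lim_{r\to\infty}A(u+r,r)$ exists and is continuous. We can arrange that $A_0\not\equiv0$ on $(-\infty,-1)$. To do so, give $A$ the data of some nonzero $B_{\omega_0}$ with $\omega_0$ large. Then (6.22) gives $A_0=B_{\omega_0}+O(1/\omega_0)$ on that interval.

Fix this $A$, and put $n=k-d-1$, so that $0\le n<\nu$. Define $A_1,\dots,A_n$, vanishing near $-\infty$, by
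$$
2(j+1)A_{j+1}'=\big(\nu(\nu+1)-j(j+1)\big)A_j. \tag{6.23}
$$
The coefficients are nonzero, so $A_n\not\equiv0$ on $(-\infty,-1)$. Now fix a new $q$ with $\int q^2A_n\,du\ne0$.

For $s\in\{0,1\}$, let $\phi$ be the nonlinear solution with the data of $\omega^{-1}(A+sB_\omega)$. These data are localized, have a common support, and have bounded energy as $\omega\to\infty$.

By (6.1) and (6.3), $|\phi|\lesssim1/\omega$ on each set $\{t\ge0,\ u\le u_1\}$. Integrating $\underline LL\phi=\Box\phi$ along incoming rays, and using $LB_\omega=0$, gives $|L\phi|\lesssim\omega^{-1}r^{-2}$ on $u=0$. So $\mathcal F_{5/3}(0)\lesssim\omega^{-2}$. By the remark ending Section 5, (6.4) holds with $\varepsilon=C/\omega$. Then (6.9) with $\alpha=\alpha_*$ gives, uniformly in $\omega$,
$$
|\phi_j(u)|\lesssim\omega^{-1}\langle u\rangle^{-2}\qquad(0\le j\le n). \tag{6.24}
$$

The function $w=\omega\phi-A-sB_\omega$ has zero data and solves $(\Box+U)w=\omega N-sUB_\omega$. By (6.2), (6.3) and (6.22), $w=O(1/\omega)$ on each set $\{t\ge0,\ u\le u_1\}$. Hence
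$$
\omega\phi_0-sB_\omega\to A_0\quad\text{locally uniformly.}
$$
Comparing powers of $x$ in (6.5) shows that $\phi_0,\dots,\phi_n$ satisfy (6.23) up to errors $O(\omega^{-2})$. Therefore $\omega\phi_j\to A_j$ locally uniformly for $1\le j\le n$.

By (6.2) and (6.24),
$$
N_k=\tfrac23\Lambda\sum_{j_1+j_2+j_3=n}\phi_{j_1}\phi_{j_2}\phi_{j_3}+O\big(\omega^{-4}\langle u\rangle^{-2}\big).
$$
The bound (6.24) controls the tails in $u$, so the Riemann–Lebesgue lemma gives
$$
\lim_{\omega\to\infty}\omega^3\int N_k\,du=\tfrac23\Lambda\int\sum_{j_1+j_2+j_3=n}A_{j_1}A_{j_2}A_{j_3}\,du+\Lambda s^2\int q^2A_n\,du .
$$
The limits for $s=0$ and $s=1$ differ, so at least one is nonzero. For that $s$ and large $\omega$, we have $\mathfrak c\ne0$. ∎
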